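\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Sp{\mathbb S}

\title{Failure of the Weinstein conjecture for hypersurfaces of weak contact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Taubes, a closed hypersurface of contact type in a symplectic
four-manifold has a closed characteristic. We show that this is false for
hypersurfaces of weak contact type, where the symplectic form is only required to be
positive on the contact planes. There is a smooth counterexample in standard $\R^4$,
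which is a three-sphere carrying the tight contact structure. More generally, every
weak symplectic filling of a contact three-manifold can be enlarged by a collar so that
its boundary has no closed characteristics. Moreover, every cooriented contact structure
on a closed three-manifold is transverse to a smooth volume-preserving flow without
periodic orbits, with any prescribed flux class. The proofs contract a plug onto a
Legendrian graph and tilt the contact planes in opposite directions along its two
halves. We apply this to the recent aperiodic trap of Gonz\'alez-Prieto, Miranda,
Peralta-Salas and Ramos, and to a pair of explicit traps which cancels the twisting
produced by a contact surgery.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The motion of a Hamiltonian system on a regular energy level $M$ of a symplectic
four-manifold $(W,\Omega)$ is determined, up to a change of time, by the two-form
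$\omega=\Omega|_M$. The trajectories are the integral curves of $\ker\omega$, and they
are called \emph{characteristics}. The level is of \emph{contact type} if
\begin{equation}\label{strong}
\omega=d\alpha\,,\qquad \alpha\wedge d\alpha>0
\end{equation}
for some one-form $\alpha$. Weinstein~\cite{We} conjectured that a closed hypersurface of
contact type has a closed characteristic. This was proved by Viterbo~\cite{Vi} in
$\R^{2n}$, by Hofer~\cite{Ho} on $\Sp^3$ and for overtwisted contact structures, and by
Taubes~\cite{Ta} on all closed three-manifolds. Apart from torus bundles over the circle,
the conclusion extends in dimension three to stable Hamiltonian structures~\cite{HT} and
to steady Euler flows~\cite{Eu}.

Some hypothesis on $\omega$ is necessary. Using the plugs introduced by Wilson~\cite{Wi},
Schweitzer~\cite{Sc} and K.~Kuperberg~\cite{KK} found flows on $\Sp^3$ without periodic
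orbits, and G.~Kuperberg~\cite{GK} gave volume-preserving examples of class $C^1$.
Smooth hypersurfaces without closed characteristics in $\R^{2n}$, $n\geq3$, go back to
Ginzburg~\cite{Gi} and Herman~\cite{He}; see also~\cite{Ci}. In $\R^4$ the best example was
for a long time the $C^2$ one of Ginzburg and G\"urel~\cite{GG}. Very recently,
Gonz\'alez-Prieto, Miranda, Peralta-Salas and Ramos~\cite{GMPR} constructed a smooth one,
together with smooth aperiodic volume-preserving flows on all closed oriented
three-manifolds.

Between these two groups of results lies the second standard notion of symplectic
convexity, which is the one appearing in the definition of a weak filling.

\begin{defi}\label{D:weak}
A \emph{Hamiltonian structure} on an oriented three-manifold $M$ is a nowhere vanishing
closed two-form $\omega$. It \emph{dominates} a cooriented contact structure
$\xi=\ker\alpha$ if
\begin{equation}\label{weak}
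\alpha\wedge\omega>0\,,\qquad\alpha\wedge d\alpha>0\,.
\end{equation}
A hypersurface of $(W,\Omega)$ is of \emph{weak contact type} if the restriction of
$\Omega$ dominates some contact structure. If $W$ is compact and $\Omega$ dominates $\xi$
on its oriented boundary $M$, then $(W,\Omega)$ is a \emph{weak filling} of $(M,\xi)$.
\end{defi}

Condition~\eqref{weak} retains much of the strength of~\eqref{strong}. It provides the
maximum principle for holomorphic curves, and a weakly fillable contact structure is
tight~\cite{Gr,El1}. Also, the boundary of a weak filling becomes stable after attaching
a suitable collar~\cite{NW}, and of contact type if $\Omega$ is exact near
it~\cite{El2}. This raises the question of whether the Weinstein conjecture holds for
hypersurfaces of weak contact type. Our first theorem answers it in the negative, already
for the simplest contact manifold.

\begin{theorem}\label{T1}
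There is a smoothly embedded three-sphere in standard symplectic $\R^4$ which has no
closed characteristics and on which the symplectic form dominates the standard tight
contact structure. It can be chosen to coincide with any given irrational ellipsoid
outside two arbitrarily small balls.
\end{theorem}

One could still hope that a sufficiently complicated contact structure forces periodic
orbits. Foliations can do so~\cite{BR}: for instance, every flow transverse to a
fibration with pseudo-Anosov monodromy has a periodic orbit. The next result shows that
contact structures never do, even among conservative flows with a given flux.

\begin{theorem}\label{T2}
Let $(M,\xi)$ be a closed cooriented contact three-manifold. Every class in $H^2(M;\R)$
contains a smooth Hamiltonian structure which dominates $\xi$ and has no closed
characteristics.
\end{theorem}

Given a positive volume form $\mu$, the equation $\iota_X\mu=\omega$ identifies
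Hamiltonian structures with nowhere vanishing divergence-free fields. The theorem can
therefore be stated as follows.

\begin{corollary}
For every positive volume form $\mu$ on $M$ there is a smooth $\mu$-preserving vector
field $X$, positively transverse to $\xi$ and without periodic orbits. The flux class
$[\iota_X\mu]$ can be prescribed arbitrarily; in particular, $X$ can be taken exact.
\end{corollary}

These structures can also be realized on the boundary of any filling.

\begin{theorem}\label{T3}
Every weak filling $(W,\Omega)$ of a closed contact three-manifold $(M,\xi)$ can be
extended, by attaching a collar diffeomorphic to $[0,1]\times M$, to a weak filling of
$(M,\xi)$ whose boundary has no closed characteristics.
\end{theorem}

The difficulty in the proofs comes from the mirror symmetry of a plug. The lower half of
the plug in~\cite{GMPR} is itself a Reeb flow on a product region, as is shown there. The
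upper half is its reflection, and reflection reverses the sign of $\alpha\wedge d\alpha$.
We therefore do not use these contact forms. We start instead from the ambient contact
structure and contract both halves onto a Legendrian graph, so that the trapped
trajectories become almost Legendrian. A tilt of the contact planes, in opposite
directions on the two halves, then makes the whole flow transverse. The admissible size
of the tilt does not depend on how far the plug has been contracted, and this is what
makes the argument work.

A plug removes only a few periodic orbits. For Theorems~\ref{T2} and~\ref{T3} we thus need
a Hamiltonian structure which dominates the given $\xi$ and has finitely many closed
characteristics. We obtain it from a contact surgery presentation of $(M,\xi)$. Each
surgery inserts a Dehn twist in the flow of an irrational ellipsoid, and we cancel this
twist with a version of G.~Kuperberg's twisted plug~\cite{GK}, to which the same tilting
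argument applies.

In Section~\ref{S2} we fix the terminology and state the results that we take from the
literature. Section~\ref{S3} contains the insertion of traps along Legendrian graphs.
There we also state the existence of structures with finitely many closed
characteristics, leaving its longer proof for Section~\ref{S5}. The three theorems are
deduced in Section~\ref{S4}, and Section~\ref{S6} discusses their relation with
pseudoconvexity. All objects are $C^\infty$, closed manifolds are connected, and
$\Sp^1=\R/\Z$.

\section{Preliminaries}\label{S2}

This section collects a local normal form, the notion of trap, and the surgery
presentation of contact three-manifolds.

\subsection{Dominated contact structures}\label{SS.dom}

Near a point, a weak contact type structure can be made to satisfy~\eqref{strong} without
changing $\omega$.

\begin{lemma}\label{L:normal}
Suppose that $\omega$ dominates $\xi$ on a closed manifold $M$, and let $m\in M$. Then
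$\omega$ dominates a contact structure $\ker\alpha$, isotopic to $\xi$, such that
$d\alpha=\omega$ near $m$.
\end{lemma}

\begin{proof}
Let $\alpha_0$ define $\xi$. Both $d\alpha_0$ and $\omega$ are positive on $\xi_m$, so
after multiplying $\alpha_0$ by a positive constant they agree there. Then
$d\alpha_0-\omega=\alpha_0\wedge\nu$ at $m$, for some covector $\nu$. Replacing
$\alpha_0$ by $e^g\alpha_0$, with $g(m)=0$ and $dg(m)=\nu$, we get $d\alpha_0=\omega$ at
$m$.

Take a local primitive $\beta$ of $\omega$. By adding the differential of a quadratic
polynomial, we may assume that $\beta$ and $\alpha_0$ have the same $1$-jet at $m$. If
$\chi_r$ is a standard cutoff function at scale $r$ around $m$, then
$\chi_r(\beta-\alpha_0)$ is $O(r)$ in the $C^1$ norm. For small $r$, the forms
$\alpha_0+s\chi_r(\beta-\alpha_0)$, $s\in[0,1]$, satisfy~\eqref{weak}. We take $s=1$ and
apply Gray's stability theorem.
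\end{proof}

We will also use the neighborhood theorem for hypersurfaces~\cite{Go}. Let $(R,\sigma)$ be
a compact surface with an area form, and let $B=R\times[-T,T]$ be a box in a hypersurface
$M\subset(W,\Omega)$ such that $\Omega|_B=\sigma$. Then, for small $e_0>0$, there is a
symplectic embedding into $W$ of
\begin{equation}\label{thick}
\big(B\times(-e_0,e_0),\ \sigma+dE\wedge dz\big)
\end{equation}
which is the inclusion on $\{E=0\}$ and meets $M$ only there. Here $z$ is the coordinate
in $[-T,T]$.

\subsection{Traps}\label{SS.traps}

The following class of local modifications includes all the ones we need.

\begin{defi}\label{D:trap}
A \emph{trap} over $(R,\sigma)$ is a pair $(\theta,L)$, where $\theta$ is a closed
one-form on $R$ and $L(x,\tau)$ is a function with compact support in
$\operatorname{int}R\times\R$. Its Hamiltonian structure is
\begin{equation}\label{trap}
\omega_{\theta,L}:=\sigma+dL\wedge(d\tau+\theta)\,.
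\end{equation}
\end{defi}

Notice that
\begin{equation}\label{trappos}
(d\tau+\theta)\wedge\omega_{\theta,L}=d\tau\wedge\sigma>0\,.
\end{equation}
Hence there is a unique field $X$ in the kernel of $\omega_{\theta,L}$ with
$(d\tau+\theta)(X)=1$. It equals $\partial_\tau$ off the support of $L$. If an orbit lies
over $x$ for $\tau\ll0$ and later lies over $x'$ for $\tau\gg0$, we say that it
\emph{crosses} the trap, and we call $x\mapsto x'$ the \emph{transit map}.

The \emph{mirror} of $(\theta,L)$ is the trap $(-\theta,-L\circ r)$, where
$r(x,\tau)=(x,-\tau)$. Its Hamiltonian structure is $r^*\omega_{\theta,L}$ and its field
is $-r_*X$. It therefore has as many closed orbits as $(\theta,L)$, and its transit map is
the inverse of that of $(\theta,L)$.

Our only source of aperiodic dynamics is the following result, which is established
in~\cite[Sections 3.1 and 3.2]{GMPR}.

\begin{theorem}[\cite{GMPR}]\label{T:GMPR}
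There exist a compact once-punctured torus $\Sigma$ with an area form $\sigma$, a compact
interval $I$ with coordinate $y$, a closed one-form $\Theta$ on $\Sigma\times I$ with
$\Theta(\partial_y)>0$, and a function $L$ vanishing near $\partial(\Sigma\times I)$, with
the following properties. The form $\sigma+dL\wedge\Theta$ has no closed characteristics,
and some characteristic enters through the lower face and never leaves $\Sigma\times I$.
\end{theorem}

In the notation of that paper, $\sigma=\omega_\Sigma$ and $\Theta=\Psi_+^*dt$, while our $L$
is their $L\circ\Psi_+$. The trapped characteristic is given by their Proposition~3.6.

Since $\partial\Sigma$ is connected, every class in $H^1(\Sigma;\R)$ has a representative
supported in the interior. So we can write $\Theta=\theta+d\tau$, where $\theta$ is a
closed form with compact support in $\operatorname{int}\Sigma$ and $\tau$ is a function
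with $\partial_y\tau>0$. Using $\tau$ as the vertical coordinate and extending $L$ by zero,
we obtain:

\begin{corollary}\label{C:trap}
There is a trap $(\theta,L)$ over a once-punctured torus, with $\theta$ supported in the
interior, which has no closed orbits and such that the orbit coming from $\tau=-\infty$
over some interior point $x_*$ does not cross it.
\end{corollary}

\begin{remark}\label{R:plug}
We recall how closed orbits are counted after a modification~\cite{Wi}. Suppose that a
flow box $R\times[-T,T]$ is replaced by a manifold with a flow which agrees with the old
one near the boundary. Assume that every orbit entering at $(x,-T)$ either stays inside
forever or leaves at $(x,T)$. Then the new closed orbits which are not contained in the
replaced region correspond injectively to old closed orbits. An old closed orbit through
an entry point of the first kind is not among them.
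\end{remark}

\subsection{Contact surgery}\label{SS.surg}

For any contact form, a Legendrian knot has a neighborhood with coordinates
$(q,p,z)\in\Sp^1\times\R^2$ in which the form is $dz+p\,dq$ and the knot is a level of
$(p,z)$ with $p=0$, see~\cite{Ge}. A \emph{contact $(\pm1)$-surgery} removes a standard
tubular neighborhood with convex boundary, glues in a solid torus with coefficient
$\pm1$ relative to the contact framing, and extends the contact structure so that it is
tight on that solid torus. This determines the resulting contact manifold.

\begin{theorem}[\cite{DG}]\label{T:DG}
Every closed cooriented contact three-manifold is obtained from the standard contact
$\Sp^3$ by contact $(\pm1)$-surgeries on a Legendrian link.
\end{theorem}

The identification can be assumed to respect coorientations, because complex conjugation
reverses the coorientation of the standard structure.

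\section{Insertion of traps along Legendrian graphs}\label{S3}

Here we prove that a closed characteristic can be removed without losing the weak contact
type condition.

\begin{prop}\label{P:remove}
Let $M$ be a closed hypersurface in $(W,\Omega)$ such that $\Omega|_M$ dominates $\xi$ and
has finitely many closed characteristics. Choose a point on each of them, and let $U$ be
a neighborhood of these points in $W$. Then the inclusion of $M$ is isotopic, by an
isotopy supported in $U$, to an embedding $\iota$ such that $\iota^*\Omega$ has no closed
characteristics and dominates a contact structure isotopic to $\xi$.
\end{prop}

In Subsection~\ref{SS.rib} we find a surface which supports the plug and can be contracted
within itself. The main construction is carried out in Subsection~\ref{SS.tilt}, and the
proposition is proved in Subsection~\ref{SS.rem}.

\subsection{A ribbon of genus one}\label{SS.rib}

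A \emph{Liouville surface} is a compact surface $R$ with a one-form $\lambda$ such that
$d\lambda>0$ and $\lambda$ is positive on the oriented boundary. The field $Z$ defined by
$\iota_Zd\lambda=\lambda$ then points outwards. For $0<\delta\leq1$, its flow at time
$\log\delta$ is an embedding
\begin{equation}\label{contr}
\varphi_\delta:R\longrightarrow R\,,\qquad \varphi_\delta^*\lambda=\delta\lambda\,,
\end{equation}
which fixes the zeros of $\lambda$. The next lemma is an instance of Giroux's ribbon
construction~\cite{Gx}. We prove it because the contact form is prescribed.

\begin{lemma}\label{L:ribbon}
Let $\alpha$ be a contact form defined near a point $m$. Every neighborhood of $m$
contains a box $R\times[-T,T]$ on which $\alpha=dz+\lambda$, where $(R,\lambda)$ is a
Liouville once-punctured torus and $m=(x_0,0)$ for a zero $x_0$ of $\lambda$.
\end{lemma}

\begin{proof}
By Darboux's theorem we may take $\alpha=dz+\frac12(x_1dx_2-x_2dx_1)$ on $\R^3$. This form
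is invariant under a transitive group of Heisenberg translations, and it is multiplied by
$s^2$ under $(x_1,x_2,z)\mapsto(sx_1,sx_2,s^2z)$. Moreover, $\lambda$ has an interior zero
on any Liouville once-punctured torus, since the Euler characteristic is $-1$. It is
therefore enough to find one such box somewhere in $\R^3$.

Take two Legendrian knots which agree near the origin with the $x_1$ and $x_2$ axes,
respectively. By general position we can assume that they do not meet elsewhere. Let
$\Gamma$ be their union. Thicken $\Gamma$ to a compact surface $R_1$ transverse to
$\partial_z$, made of a horizontal disk at the origin and two bands. It is oriented by
$d\alpha$, and the ends of the bands alternate around the disk, so it is a
once-punctured torus. Flowing along $\partial_z$ we get an embedded box
$R_1\times[-2T,2T]$, on which $\alpha=dz+\lambda_1$ with $\lambda_1=\alpha|_{R_1}$.

Choose thin regular neighborhoods $R\subset R_1$ of $\Gamma$ whose boundary curves are
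uniformly Lipschitz and converge uniformly to a closed edge path in $\Gamma$. As $\Gamma$
is Legendrian, the integrals of $\lambda_1$ over subarcs of $\partial R$ tend to zero
uniformly. On the other hand, $\int_{\partial R}\lambda_1=\int_Rd\lambda_1>0$. Let $\nu$ be
a positive one-form on $\partial R$ with this same integral. For thin $R$ we then have
$\nu-\lambda_1=db$ on $\partial R$, with $|b|<T$. Extend $b$ to $R$ keeping this bound. The
graph of $b$ carries the Liouville form $\lambda=\lambda_1+db$, and its flow for times in
$[-T,T]$ sweeps out the required box.
\end{proof}

\subsection{Tilting the contact planes}\label{SS.tilt}

We consider two kinds of triples $(R,\lambda,\theta)$:
\begin{enumerate}
\item[(a)] $(R,\lambda)$ is a Liouville once-punctured torus, and $\theta$ is a closed
one-form with compact support in its interior.
\item[(b)] $R=\Sp^1\times[-w,w]$, $\lambda=p\,dq$ and $\theta=dq$. In this case
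$\varphi_\delta(q,p)=(q,\delta p)$.
\end{enumerate}

\begin{prop}\label{P:insert}
Let $(R,\lambda,\theta)$ be of type \textup{(a)} or \textup{(b)}, and let $(\theta,L_+)$
and $(-\theta,L_-)$ be traps over $(R,d\lambda)$. Put $B=R\times[-T,T]$ and
$\alpha=dz+\lambda$, and fix $e_0>0$. There is $\varepsilon>0$ such that, for all
sufficiently small $\delta>0$, there exist an embedding
$\iota:B\to B\times(-e_0,e_0)$ and a contact form $\alpha'$ on $B$ with these properties.
\begin{enumerate}
\item[(i)] $\iota$ is isotopic to the inclusion of $\{E=0\}$, and $\alpha'$ is homotopic
to $\alpha$ through contact forms. Both deformations are supported in the interior.
\item[(ii)] The form $\omega':=\iota^*(d\lambda+dE\wedge dz)$ satisfies
$\alpha'\wedge\omega'>0$.
\item[(iii)] The supports of $L_\pm$ lie in $\{|\tau|<T/(4\varepsilon)\}$. On this set
consider the embeddings
\[
j_\pm(x,\tau):=\big(\varphi_\delta(x),\,\mp T/2+\varepsilon\tau\big)\,.
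\]
Then $j_\pm^*\omega'=\delta\,\omega_{\pm\theta,L_\pm}$, and $\omega'=d\lambda$ outside their
images.
\end{enumerate}
The constant $\varepsilon$ and the range of $\delta$ are uniform when $L_\pm$ vary in a
$C^1$-bounded family with supports in a fixed compact set.
\end{prop}

Thus an orbit entering $B$ over $\varphi_\delta(R)$ meets first a copy of the trap
$(\theta,L_+)$ and then a copy of $(-\theta,L_-)$. Orbits cross $\{z=0\}$ only upwards, so
any closed orbit in $B$ lies in one of the two copies.

\begin{proof}
\noindent{\bf Step 1: A tilt whose size does not depend on $\delta$.}
For $\delta\leq1/2$ we define a one-form $\theta_\delta$ with compact support in
$\operatorname{int}R$. In case (a), it is the push-forward of $\theta$ by
$\varphi_\delta$, extended by zero. In case (b), it is $\chi(p)\,dq$, where $\chi$ is a
fixed cutoff function equal to $1$ on $[-w/2,w/2]$. In both cases
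\begin{equation}\label{bounds}
\varphi_\delta^*\theta_\delta=\theta\,,\qquad |d\theta_\delta|\leq C\,d\lambda\,,\qquad
|\lambda\wedge\theta_\delta|\leq C\,d\lambda\,,
\end{equation}
with $C$ independent of $\delta$. In case (b) this is clear. In case (a) the form
$\theta_\delta$ is closed, and the last inequality holds because
$\varphi_\delta^*(\lambda\wedge\theta_\delta)=\delta\,\lambda\wedge\theta$ and
$\varphi_\delta^*d\lambda=\delta\,d\lambda$.

Fix a function $f:[-T,T]\to[-1,1]$ which vanishes near the endpoints, equals $1$ on
$[-3T/4,-T/4]$ and equals $-1$ on $[T/4,3T/4]$. The forms
$\alpha_s:=dz+\lambda+sf(z)\theta_\delta$ satisfy
\[
\alpha_s\wedge d\alpha_s
=dz\wedge\big(d\lambda+sf\,d\theta_\delta-sf'\,\lambda\wedge\theta_\delta\big)\,.
\]
Choose $\varepsilon>0$ with $\varepsilon C(1+\max|f'|)<1$, and small enough for the
condition on the supports in (iii). By~\eqref{bounds}, $\alpha_s$ is a contact form for all
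$s\in[0,\varepsilon]$ and all $\delta\leq1/2$. We set $\alpha':=\alpha_\varepsilon$.

\smallskip
\noindent{\bf Step 2: Transversality.}
Define $\omega'$ by the formulas in (iii). They fit together smoothly because
$j_\pm^*d\lambda=\delta\,d\lambda$ and $L_\pm$ have compact support. Outside the images of
$j_\pm$ we have $\alpha'\wedge\omega'=dz\wedge d\lambda>0$. On these images,
\[
j_\pm^*\alpha'=\varepsilon(d\tau\pm\theta)+\delta\lambda\,,
\]
so~\eqref{trappos} gives
\[
j_\pm^*(\alpha'\wedge\omega')
=\delta\big(\varepsilon\,d\tau\wedge d\lambda
+\delta\,\lambda\wedge dL_\pm\wedge(d\tau\pm\theta)\big)\,.
\]
The three-form $\lambda\wedge dL_\pm\wedge(d\tau\pm\theta)$ has compact support and does not
depend on $\delta$. Since $\varepsilon$ is already fixed, the right-hand side is positive
for small $\delta$.

\smallskip
\noindent{\bf Step 3: Realization as a hypersurface.}
Following the idea of~\cite[Section 4]{GMPR}, we change the energy and the position on the
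surface simultaneously. Let $\psi_s$ be the flow of the field $V$ defined by
$\iota_Vd\lambda=\theta$. In case (a) this field has compact support. In case (b) it is
$\partial_p$, and we regard $\psi_s$ and $\varphi_\delta$ as maps of the whole cylinder
$\Sp^1\times\R$. Since $\theta$ is closed, the map $(x,s)\mapsto\psi_s(x)$ pulls $d\lambda$
back to $d\lambda+ds\wedge\theta$.

Let $\iota$ be the inclusion of $\{E=0\}$ outside the images of $j_\pm$, and put
\begin{equation}\label{emb}
\iota\big(j_\pm(x,\tau)\big):=\Big(\varphi_\delta\big(\psi_{\pm L_\pm(x,\tau)}(x)\big),\
\mp\frac T2+\varepsilon\tau,\ \frac\delta\varepsilon L_\pm(x,\tau)\Big)\,.
\end{equation}
Where $L_\pm=0$ this is again the inclusion. For small $\delta$ the image is contained in
$B\times(-e_0,e_0)$. The pull-back of $d\lambda+dE\wedge dz$ by~\eqref{emb} is
\[
\delta\,(d\lambda\pm dL_\pm\wedge\theta)+\delta\,dL_\pm\wedge d\tau
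=\delta\,\omega_{\pm\theta,L_\pm}\,,
\]
as required.

The last two components of~\eqref{emb} determine $\tau$ and the value $L_\pm(x,\tau)$. The
first one then determines $x$, and all of this depends smoothly on the image point. So
\eqref{emb} is an injective immersion. Points where $L_\pm\neq0$ are sent off $\{E=0\}$,
and the two copies occupy disjoint ranges of $z$. Hence $\iota$ is an embedding.
Replacing $L_\pm$ by $uL_\pm$, $u\in[0,1]$, gives the isotopy in (i). Finally, all the
conditions imposed on $\varepsilon$ and $\delta$ involve only the supports and the $C^1$
norms of $L_\pm$.
\end{proof}

\subsection{Removal of closed characteristics}\label{SS.rem}

\begin{proof}[Proof of Proposition~\ref{P:remove}]
It suffices to remove one closed characteristic $\gamma$, without creating new ones, by a
modification in an arbitrarily small neighborhood of a point $m\in\gamma$. By
Lemma~\ref{L:normal} we may assume that $\Omega|_M=d\alpha$ near $m$, with $\xi=\ker\alpha$.
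Lemma~\ref{L:ribbon} provides a small box $B=R\times[-T,T]$ in that region, with
$\alpha=dz+\lambda$, $m=(x_0,0)$ and $\lambda(x_0)=0$. We identify a thickening of $B$ in
$W$ with~\eqref{thick}.

Take the trap of Corollary~\ref{C:trap}. Multiplying $\sigma$ and $L$ by the same positive
constant does not change its orbits, so we may assume that $(\Sigma,\sigma)$ and
$(R,d\lambda)$ have equal areas. By Moser's theorem for manifolds with
boundary~\cite{Ba}, there is an area-preserving diffeomorphism between them. After
composing with a Hamiltonian diffeomorphism, it sends $x_*$ to $x_0$. We now have a trap
$(\theta,L)$ over $(R,d\lambda)$, and $(R,\lambda,\theta)$ is of type (a).

Apply Proposition~\ref{P:insert} to this trap and its mirror, and extend $\iota$ and
$\alpha'$ by the inclusion and by $\alpha$. Then $\iota^*\Omega$ dominates $\ker\alpha'$,
which is isotopic to $\xi$ by Gray's theorem. There are no closed characteristics inside
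$B$. Since the two transit maps are inverse to each other, an orbit which enters and
leaves $B$ does so over the same point of $R$. The orbit entering over
$x_0=\varphi_\delta(x_*)$ never leaves. By Remark~\ref{R:plug}, the characteristic $\gamma$
has disappeared and no new closed one has been created.
\end{proof}

\subsection{Structures with finitely many closed characteristics}\label{SS.fin}

To use Proposition~\ref{P:remove} on a general contact manifold we need the next
statement. It will be proved in Section~\ref{S5}.

\begin{prop}\label{P:finite}
Let $(M,\xi)$ be a closed cooriented contact three-manifold. There exist a contact form
$\alpha$ for $\xi$, a surjective linear map $u:\R^k\to H^2(M;\R)$, and closed two-forms
$\eta_a$ depending smoothly on $a$ near $0\in\R^k$, with $\eta_0=0$ and $[\eta_a]=u(a)$,
such that the following holds for all small $a$. The form
\[
\Omega_a:=d(t\alpha)+\eta_a
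\]
is symplectic on $(\frac12,\frac32)\times M$, and the inclusion of $\{1\}\times M$ is
isotopic to an embedding $\iota$ for which $\iota^*\Omega_a$ has finitely many closed
characteristics and dominates a contact structure isotopic to $\xi$.
\end{prop}

\section{Aperiodic hypersurfaces: proof of Theorems~\ref{T1}, \ref{T2} and~\ref{T3}}\label{S4}

We now combine Propositions~\ref{P:remove} and~\ref{P:finite}.

\subsection{The sphere in $\R^4$}

The ellipsoid $\{|z_1|^2+c|z_2|^2=1\}\subset\C^2$, with $c>0$ irrational, is of contact
type and carries the standard tight contact structure. Its only closed characteristics
are the two coordinate circles. Theorem~\ref{T1} follows by applying
Proposition~\ref{P:remove}, with $U$ the union of two small balls centered on these
circles.

\subsection{Arbitrary contact structures and cohomology classes}

Let $v\in H^2(M;\R)$ and choose $a^0$ with $u(a^0)=v$. For a large constant $C$, apply
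Proposition~\ref{P:finite} with $a=a^0/C$, and then Proposition~\ref{P:remove}. We obtain
an embedding $\iota$, isotopic to the inclusion of $\{1\}\times M$, such that
$\iota^*\Omega_a$ has no closed characteristics and dominates a contact structure
isotopic to $\xi$. The form $C\iota^*\Omega_a$ has the same properties, and its class is
$Cu(a)=v$. Pulling it back by the isotopy, we may assume that it dominates $\xi$ itself.
This proves Theorem~\ref{T2}.

\subsection{Weak fillings}

Let $(W,\Omega)$ be a weak filling of $(M,\xi)$, and write $\omega=\Omega|_M$. We take
$\alpha$, $u$ and $\eta_a$ from Proposition~\ref{P:finite}, and use a collar deformation of
the kind introduced in~\cite{El2,NW}.

Since $\alpha\wedge\omega>0$, a collar of $\partial W$ is symplectomorphic to
$(-e,0]\times M$ with the form $\omega+d(t\alpha)$. This form remains symplectic for all
$t\geq0$, because its square is $2\,dt\wedge\alpha\wedge(\omega+t\,d\alpha)$. Choose $a^0$
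with $u(a^0)=[\omega]$. The forms $C\eta_{a^0/C}$ are cohomologous to $\omega$, and they
converge in the $C^\infty$ topology as $C\to\infty$. Hence
\[
C\eta_{a^0/C}-\omega=d\gamma_C
\]
for one-forms $\gamma_C$ which are bounded in $C^1$. Let $\chi$ be a function equal to $0$
on $(-\infty,\frac18]$ and to $1$ on $[\frac14,\infty)$. On $[0,\infty)\times M$ define
\[
\widehat\Omega:=\omega+d\big(t\alpha+\chi(t/C)\gamma_C\big)\,.
\]
For $t\leq C/8$ this is the previous form. For $t\geq C/8$,
\[
\widehat\Omega^2
=2\,dt\wedge\big(\alpha+C^{-1}\chi'\gamma_C\big)\wedge\big(t\,d\alpha+\omega+\chi\,d\gamma_C\big)
=2t\,dt\wedge\big(\alpha\wedge d\alpha+O(C^{-1})\big)\,.
\]
So $\widehat\Omega$ is a symplectic extension of $\Omega$ when $C$ is large.

After dividing $t$ by $C$, the region $C/2<t<3C/2$ becomes
$\big((\frac12,\frac32)\times M,\,C\Omega_{a^0/C}\big)$. By
Propositions~\ref{P:finite} and~\ref{P:remove}, it contains a hypersurface, isotopic to
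$\{t=C\}$, which has no closed characteristics and on which $\widehat\Omega$ dominates a
contact structure isotopic to $\xi$. By isotopy extension, the compact domain that it
bounds is $W$ with a collar attached. This is the filling claimed in Theorem~\ref{T3}.

\section{Cancellation of contact surgeries}\label{S5}

It remains to prove Proposition~\ref{P:finite}. In Subsection~\ref{SS.twist} we construct
two traps over an annulus whose combined transit map is a Dehn twist. In
Subsection~\ref{SS.model} we write contact surgery so that it inserts the opposite twist
in the Reeb flow. The pieces are assembled in Subsection~\ref{SS.proof}.

\subsection{A pair of twisting traps}\label{SS.twist}

A compactly supported isotopy of the annulus cannot produce a Dehn twist. A pair of traps
can, because the rotation angle is allowed to jump by a full turn across the trapped
orbits. This is the principle behind the twisted plug of~\cite{GK}. We need it in the
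form of Definition~\ref{D:trap}, with $\sigma=dp\wedge dq$.

\begin{lemma}\label{L:twist}
Let $n\in\{1,-1\}$ and $0<r_1<1$. There are traps $(dq,L_+)$ and $(-dq,L_-)$, supported in
$\{|p|\leq r_1\}$, and a smooth function $h:\R\to\R$ with
\begin{equation}\label{h}
h=0\ \text{ on }(-\infty,-r_1]\,,\qquad h=n\ \text{ on }[r_1,\infty)\,,\qquad
\int_\R p\,h'(p)\,dp=0\,,
\end{equation}
with the following properties. Each trap has exactly one closed orbit. The orbits arriving
with $p=0$ do not cross the first trap. All the other arriving orbits cross both traps,
and the composition of the transit maps is $(q,p)\mapsto(q-h(p),p)$.
\end{lemma}

\begin{proof}
Let $P(p,\tau)$ be a function equal to $p$ outside a compact set, and take $L=P-p$. Then
\[
\omega_{dq,L}=dP\wedge(dq+d\tau)-dp\wedge d\tau\,,\qquad
X=P_p\,\partial_\tau-P_\tau\,\partial_p+(1-P_p)\,\partial_q\,.
\]
So the orbits project to trajectories of the Hamiltonian flow of $P$ in the
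$(p,\tau)$-plane. Along an orbit, the increment of $q$ is the elapsed time minus the
increment of $\tau$.

Write $p=r\cos\phi$ and $\tau=r\sin\phi$. For the first trap we take $P=p\,m(r)$, where $m$
is nondecreasing, $m=r^2$ near $0$, and $m=1$ for $r\geq r_1$. We have
$P_p=m+p^2m'/r>0$ away from the origin. Hence each level $\{P=c\}$ with $c\neq0$ is a
graph over the $\tau$ axis, and the corresponding orbits cross the trap, preserving $p$
and rotating by
\[
D(c)=\int_{-1}^1\frac{d\tau}{P_p}-2\,.
\]
Here and below the integrals are taken along $\{P=c\}$. The level $\{P=0\}$ is the line
$p=0$. It consists of the origin, over which there is a closed orbit, and two half-lines
asymptotic to it.

Next, let $v(p)<1$ be a smooth function equal to $3np/(2\pi)$ near $0$. Put
\[
\Phi(p,\tau):=\Big(p,\frac{\tau}{1-v(p)}\Big)\,,\qquad \bar P:=P\circ\Phi\,.
\]
The function $\bar P$ also equals $p$ outside a compact set, and its levels are the
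preimages of those of $P$. Since $\Phi^*\big((1-v)\,dp\wedge d\tau\big)=dp\wedge d\tau$, the
trap defined by $\bar P$ has one closed orbit and rotates the level $c\neq0$ by
\[
\bar D(c)=\int_{-1}^1\frac{1-v(p)}{P_p}\,d\tau-2\big(1-v(c)\big)\,.
\]
Our second trap is its mirror. The total rotation is then
\begin{equation}\label{rho}
\rho(c):=D(c)-\bar D(c)=\int_{-1}^1\frac{v(p)}{P_p}\,d\tau-2v(c)\,.
\end{equation}
It is smooth for $c\neq0$ and vanishes for $|c|\geq r_1$. For each $\tau$, the change of
variable $c=P(p,\tau)$ maps $[-r_1,r_1]$ onto itself, and it shows that
$\int\rho(c)\,dc=0$.

We claim that $\rho$ is the sum of a smooth function and a jump of size $n$ at $c=0$. Fix
a disk $\{r\leq r_0\}$ on which $P=pr^2$ and $v=3np/(2\pi)$. For $c$ near $0$, the levels
of $P$ are regular outside this disk and transverse to its boundary. So the part of the
integral in~\eqref{rho} which lies outside the disk is smooth in $c$. Inside the disk,
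$d\tau/P_p$ is the time element, and Euler's identity gives
\[
\dot\phi=\frac{pP_p+\tau P_\tau}{r^2}=3p\,.
\]
This part of the integral is therefore $n/(2\pi)$ times the increment of $\phi$. The
trajectory enters the disk at the angle $-\arccos(c/r_0^3)$ and leaves at the angle
$\arccos(c/r_0^3)$. It passes through the half-plane $p>0$ if $c>0$, and through $p<0$ if
$c<0$. Thus the increment of $\phi$ is
\[
2\arccos(c/r_0^3)\quad\text{if }c>0\,,\qquad
2\arccos(c/r_0^3)-2\pi\quad\text{if }c<0\,,
\]
and the claim follows.

Consequently $h:=n\mathbf 1_{\{c>0\}}-\rho$ extends smoothly to $\R$, and
$\rho\equiv-h$ modulo $\Z$. The first two conditions in~\eqref{h} are clear. Since
$\int\rho=0$, we have $\int_{-r_1}^{r_1}h=nr_1$, and the third condition follows on
integrating by parts.
\end{proof}

\subsection{A model for contact surgery}\label{SS.model}

We use the description of contact surgery as a cut along a ribbon, compare~\cite{Av}. Let
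$\Lambda=\{p=0,\ z=z_0\}$ be a Legendrian knot in a neighborhood where the contact form is
$dz+p\,dq$. Given $h$ as in~\eqref{h}, the function $K(c):=\int_{-\infty}^csh'(s)\,ds$
vanishes for $|c|\geq r_1$. The map
\begin{equation}\label{glue}
g(q,p,z):=\big(q+h(p/\delta),\ p,\ z-\delta K(p/\delta)\big)
\end{equation}
preserves $dz+p\,dq$, and it is the identity for $|p|\geq\delta r_1$.

Replace the neighborhood by the union of its two pieces $\{z\leq z_0\}$ and
$\{z\geq z_0-\delta K(p/\delta)\}$, glued along their horizontal faces by $g$. For small
$\delta$, nothing changes outside the interior of a fixed solid torus
$N=\{p^2+(z-z_0)^2\leq r_2^2\}$. The contact form descends to the new manifold. Its Reeb
orbits cross the modified region with the transit map
\begin{equation}\label{surgtransit}
(q,p)\longmapsto\big(q+h(p/\delta),p\big)\,.
\end{equation}

\begin{lemma}\label{L:surgery}
This operation is a contact $(+1)$-surgery on $\Lambda$ for one of the values $n=\pm1$, and
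a contact $(-1)$-surgery for the other.
\end{lemma}

\begin{proof}
The solid torus $N$ is a standard neighborhood of $\Lambda$, with boundary transverse to
the contact field $p\,\partial_p+(z-z_0)\,\partial_z$. The annulus $\{z=z_0\}$ induces the
contact framing. Regluing along it by a Dehn twist is a surgery with coefficient $\pm1$
relative to this framing, and the two signs of the twist give the two coefficients.

We check that the new solid torus is tight. Its universal cover is obtained by letting $q$
range over $\R$. Formula~\eqref{glue} then defines an automorphism of
$(\R^3,dz+p\,dq)$. Map the lower piece to $\{z\leq z_0\}$ by the inclusion, and the upper
piece to $\{z\geq z_0\}$ by $g^{-1}$. This is a contact embedding of the universal cover
into standard $\R^3$, which is tight.
\end{proof}

\subsection{Proof of Proposition~\ref{P:finite}}\label{SS.proof}\hfill

\smallskip
\noindent{\bf Step 1: The contact form.}
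Give $\Sp^3$ the contact form of an irrational ellipsoid, which has two closed Reeb
orbits. Let $\Lambda_1,\dots,\Lambda_k$ be a link as in Theorem~\ref{T:DG}. Choose disjoint
neighborhoods
\[
N_i=\Sp^1\times[-3w,3w]\times[-3T,3T]\,,
\]
in which the form is $dz+p\,dq$ and $\Lambda_i=\{p=0,\ z=2T\}$. We use the upper third of
$N_i$ for the surgery, the middle third for the traps, and the lower third to change the
cohomology class.

Fix $r_1<\min(1,w/2)$. For each $i$, take $h_i$ and $L_{i,\pm}$ from Lemma~\ref{L:twist},
with the sign $n_i$ for which Lemma~\ref{L:surgery} gives the required surgery. Let
$R=\Sp^1\times[-w,w]$ and $e_0=1/2$. Fix $\delta$ so small that the surgery model fits in
$\{T<z<3T\}$, and that Proposition~\ref{P:insert} applies on $R\times[-T,T]$ to all the
translated pairs $L_{i,\pm}(p-a_i,\tau)$ with $|a_i|\leq r_1$. Performing the surgeries
with this $\delta$, we obtain $(M,\xi)$ together with a contact form $\alpha$. We keep the
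name $N_i$ for the modified neighborhoods.

\smallskip
\noindent{\bf Step 2: The cohomology classes.}
Let $\kappa(z)$ be a function with integral $1$ and support in $(-3T,-T)$. For
$|a_i|\leq r_1$ put
\[
b_i(p):=h_i(p/\delta)-h_i(p/\delta-a_i)\,.
\]
Define $\eta_a:=b_i(p)\kappa(z)\,dp\wedge dz$ on the lower third of $N_i$, and extend it by
zero. This form is closed, depends smoothly on $a$, and vanishes for $a=0$. So for small
$a$ the form $\Omega_a$ is symplectic and $\alpha\wedge(d\alpha+\eta_a)>0$. In the lower
third, the kernel of $d\alpha+\eta_a$ is spanned by $\partial_z-b_i\kappa\,\partial_q$. The
transit map there is
\begin{equation}\label{fluxtransit}
(q,p)\longmapsto\big(q-b_i(p),p\big)\,.
\end{equation}

Since $\int b_i\,dp=\delta n_ia_i$, the class $[\eta_a]$ is Poincar\'e dual to
$\sum_i\pm\delta a_i[c_i]$, where $c_i=\{p=0,\ z=-2T\}\subset N_i$ and the signs do not
depend on $a$. In particular it is a linear function $u(a)$. The curve $c_i$ is a push-off
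of $\Lambda_i$ along the contact framing. As the surgery coefficient is $\pm1$, it is
homologous in $M$ to a meridian of $\Lambda_i$, up to sign. The meridians generate
$H_1(M)$, so $u$ is surjective.

\smallskip
\noindent{\bf Step 3: Insertion of the traps.}
Over the middle third of $N_i$ we have
\[
\Omega_a=d(tp)\wedge dq+dt\wedge dz\,.
\]
In the coordinates $(q,tp,z)$ and $E=t-1$, this region contains the
thickening~\eqref{thick} of $R\times[-T,T]$ with $e_0=1/2$. We apply
Proposition~\ref{P:insert} there, with the traps $L_{i,\pm}(p-a_i,\tau)$. This gives an
embedding $\iota$, isotopic to the inclusion of $\{1\}\times M$, and a contact form
$\alpha'$, homotopic to $\alpha$ through contact forms, such that
$\alpha'\wedge\iota^*\Omega_a>0$. By Gray's theorem, $\ker\alpha'$ is isotopic to $\xi$.

\smallskip
\noindent{\bf Step 4: The closed characteristics.}
Consider a characteristic entering $N_i$ at $(q,p)$. If $p=\delta a_i$, it never leaves the
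first trap. Otherwise it crosses the three parts of $N_i$, and $p$ is preserved.
By~\eqref{fluxtransit}, Lemma~\ref{L:twist} and~\eqref{surgtransit}, its total rotation
modulo $\Z$ is
\[
-b_i(p)-h_i(p/\delta-a_i)+h_i(p/\delta)=0\,.
\]
It therefore leaves $N_i$ at the same point as the Reeb orbit of the ellipsoid. By
Remark~\ref{R:plug}, at most two closed characteristics are not contained in one of the
$N_i$. Each $N_i$ contains exactly two, one in each trap. Hence $\iota^*\Omega_a$ has at
most $2k+2$ closed characteristics, and the proof is complete.\qed

\section{Final remarks}\label{S6}

We end by reformulating Theorem~\ref{T1} in terms of pseudoconvexity and by indicating
what the method leaves open.

\subsection{Almost complex convexity}

Let $S\subset\R^4$ be the sphere of Theorem~\ref{T1} and let $\xi=\ker\alpha$ be the
dominated contact structure. Along $S$, the plane field $\xi$ and its symplectic
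orthogonal are complementary symplectic subbundles. Choose a compatible complex structure
on each of them, and extend their sum to a compatible almost complex structure $J$ on
$\R^4$ which is standard outside a compact set. The complex tangencies of $S$ are then the
planes of $\xi$. Its Levi form is a positive multiple of $d\alpha(\cdot,J\cdot)|_\xi$, which
is positive definite by~\eqref{weak}. We obtain:

\begin{corollary}
There are a compatible almost complex structure $J$ on standard symplectic $\R^4$ and a
smoothly embedded ball whose boundary is strictly $J$-convex and has no closed
characteristics.
\end{corollary}

\subsection{The integrable case}

We do not prove that $J$ can be taken to be the standard complex structure of $\C^2$. The
embedding~\eqref{emb} gives no control on the second fundamental form, and hence none on
the usual Levi form. Whether a strictly pseudoconvex hypersurface in $\C^2$ must have a
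closed characteristic is a separate question, which the present argument does not decide.

\end{document}
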